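# Global minimality of the Schoen–Wolfson cone and of double coverings in nearly incompressible planar elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a recent paper (arXiv:2402.11545), Dick, Le Gia, McLean, Mustapha and Tran handled a variable shear modulus by integrating a weighted Jacobian by parts, so that only the gradient of the weight remains. We apply this device, with a weight adapted to the unknown map, to three global minimization problems. First, we prove that the (1,2) cone of Schoen and Wolfson is the unique area minimizer among Lagrangian discs with its boundary. Previously some cone of their family was known to minimize, but none had been identified. Second, we deduce the double covering conjecture of incompressible elasticity, for the neo-Hookean energy and for all planar Ogden energies with exponents at least one. Third, we show that the radial double covering of Bauman, Owen and Phillips is the unique global minimizer of the compressible problem, for every convex volumetric energy that blows up under total compression. Some examples are given at the end.

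## 1 Introduction

This work concerns three planar variational problems in which a Jacobian is prescribed or penalized. Each has a well-known symmetric, singular equilibrium, and the question is whether that equilibrium is a global minimizer. We identify $\mathbb R^2$ with $\mathbb C$, write $z=re^{i\theta}$, and denote by $B_r$ the disc $\{|z|<r\}$, with $B=B_1$. For $u\in H^1(B;\mathbb C)$,
$$
Ju:=\det\nabla u=|u_z|^2-|u_{\bar z}|^2,\qquad \tfrac12|\nabla u|^2=Ju+2|u_{\bar z}|^2. \tag{1.1}
$$

The first problem is the Lagrangian Plateau problem. A map $\ell=(f,g):B\to\mathbb C^2$ is called *Lagrangian* if $Jf=Jg$ a.e. The isometry $(f,g)\mapsto(f,i\bar g)$ turns this into the usual condition for the standard symplectic form. The area and the Dirichlet energy of $\ell$ are
$$
A(\ell)=\int_B|\partial_1\ell\wedge\partial_2\ell|,\qquad E(\ell)=\frac12\int_B|\nabla\ell|^2 .
$$
Schoen and Wolfson [13] showed that the singularities of area-minimizing Lagrangian surfaces, other than branch points, are modelled on the cones
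$$
C_{p,q}=\big\{t(\sqrt q\,e^{ip\theta},\sqrt p\,e^{iq\theta}):0\le t\le1,\ \theta\in\mathbb R\big\},\qquad p,q\ge1\ \text{coprime},\quad p\ne q .
$$
These cones are unstable if $|p-q|>1$. An indirect argument shows that at least one cone with $|p-q|=1$ minimizes area [13, 11], but it does not say which. All of them occur as singularities of stationary surfaces [9]. We compare $C_{1,2}$ with all maps such that
$$
\ell\in H^1(B;\mathbb C^2),\qquad Jf=Jg\ \text{a.e.},\qquad \ell|_{\partial B}=(\sqrt2\,w,\,w^2), \tag{A1}
$$
where $w:\partial B\to\partial B$ is any continuous map of degree one. This class contains all Lagrangian discs of the usual Plateau class that span the boundary of $C_{1,2}$.

The second problem comes from incompressible elasticity. The admissible deformations satisfy
$$
u\in H^1(B;\mathbb C),\qquad Ju=1\ \text{a.e.},\qquad u|_{\partial B}=z^2/\sqrt2 . \tag{A2}
$$
The double covering $u_{\rm dc}=re^{2i\theta}/\sqrt2$, which goes back to Ball [2], belongs to this class. The double covering conjecture, studied by Bevan [4], asserts that $u_{\rm dc}$ minimizes $\int_B|\nabla u|^2$ under (A2). Bevan proved this for competitors whose Fourier coefficients are suitably restricted. Bevan and Deane [5] treated inner and outer variations of $u_{\rm dc}$ separately.

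The third problem is the compressible counterpart. We assume that
$$
H:(0,\infty)\to\mathbb R\ \text{is convex},\qquad H(t)\to\infty\ \text{as}\ t\to0 . \tag{A3}
$$
For $\delta>0$ we minimize
$$
I(u)=\int_B\Big(\tfrac12|\nabla u|^2+H(Ju)\Big)
$$
over the class $\mathcal U_\delta$ of maps $u\in H^1(B;\mathbb C)$ with $Ju>0$ a.e. and $u|_{\partial B}=\sqrt{\delta/2}\,z^2$. A map of the form $\rho(r)e^{2i\theta}$ with $\rho\ge0$ is called *radial*. For a class of smooth functions $H$, Bauman, Owen and Phillips [3] constructed a radial equilibrium that is $C^1$ but not $C^2$, and whose Jacobian vanishes at the origin. Bevan and Yan [6] proved its minimality within a subclass of the admissible maps. Global minimality was left open. (This account of earlier work is to the best of our knowledge, and has not been checked against the most recent preprints.)

Our starting point is the reformulation in [8, Section 5]. In the plane, the strain $\varepsilon(u)$ satisfies $2|\varepsilon(u)|^2=|\nabla u|^2+(\nabla\cdot u)^2-2Ju$. A variable shear modulus $\mu$ therefore puts the term $\mu Ju$ into the elastic energy. For $u=u^1+iu^2$ vanishing on the boundary, the step taken in [8] amounts to
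$$
\int_B\mu\,Ju=-\int_B u^1\,d\mu\wedge du^2 . \tag{1.2}
$$
The right side is of lower order, and it is absorbed in [8] by assuming that $\nabla\mu$ is small.

In our problems $\mu$ is a Lagrange multiplier, such as a multiple of $\log|z|$. Its gradient is not small. However, the right side of (1.2) is then diagonal in Fourier modes, so smallness can be replaced by an exact condition. Bevan [4] carried out this computation in the fixed polar coordinates of the body. There the mode $j$ receives the weight $j^2-\frac32j$, which is negative for $j=1$. We remove this obstruction by letting the multiplier follow the competitor.

The main results are stated in the next section. In Section 3 we place the multiplier in conformal coordinates on the competing surface, where the weights become $j^2\pm j\ge0$. Its pole is chosen by the centre of mass normalization of Hersch [10]. Section 4 provides the multipliers for the compressible problem. In Section 5 we let the level circles of the multiplier slide inside the body, by an argument modelled on the comparison principles of dynamic programming. Circle-by-circle comparisons with fixed centre were used in elasticity by Sivaloganathan and Spector [14]. Section 6 contains examples.

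**Remark 1.1.** We use neither Euler–Lagrange equations nor regularity theory. We do not decide whether $C_{p,p+1}$ minimizes area when $p\ge2$ (see Example 3), and we do not consider competing surfaces of higher genus.

## 2 Estimations of the minimal energy

We write $\langle\cdot\rangle$ for the mean over $\theta\in(0,2\pi)$, and $\hat u_j(r)=\langle u(re^{i\theta})e^{-ij\theta}\rangle$ for Fourier coefficients. For $u\in H^1(B;\mathbb C)$ and $0<r\le1$, Stokes' theorem and density give
$$
\int_{B_r}Ju=\pi\sum_{j\in\mathbb Z}j\,|\hat u_j(r)|^2,\qquad \int_{B_r}u_z=\pi r\,\hat u_1(r). \tag{2.1}
$$
We need two known results. The first is the measurable Riemann mapping theorem, together with standard properties of quasiconformal maps.

**Theorem 2.1** ([1]). *Let $M$ be a measurable field of positive definite symmetric $2\times2$ matrices on $B$ whose eigenvalue ratio is bounded. There is a quasiconformal map $\psi$ of $B$ onto itself with*
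$$
\nabla\psi^T\nabla\psi=J\psi\;M/\sqrt{\det M}\quad\text{a.e.}
$$
*It extends to an orientation-preserving homeomorphism of $\bar B$. Composition with $\psi^{-1}$ preserves $H^1(B)$ and $H^1_0(B)$, and the chain rule and the change of variables formula hold.*

**Theorem 2.2** ([7]). *If $w:\partial B\to\partial B$ is continuous and belongs to $H^{1/2}$, then $\deg w=\sum_j j|\hat w_j|^2$.*

The cone $C_{1,2}$ is parametrized conformally and injectively by
$$
\ell_0=r^{\sqrt2}\big(\sqrt2\,e^{i\theta},e^{2i\theta}\big),\qquad A(\ell_0)=E(\ell_0)=3\sqrt2\,\pi .
$$
Our first result says that no Lagrangian disc does better.

**Theorem 2.3.** *If $\ell$ satisfies (A1), then $A(\ell)\ge3\sqrt2\,\pi$. Equality holds if and only if $\ell$ pushes the measure $|\partial_1\ell\wedge\partial_2\ell|\,dx$ forward to the area measure of $C_{1,2}$.*

**Proof.** We first make $\ell$ almost conformal, following Morrey [12]. Let $M=\nabla\ell^T\nabla\ell$, and put $M_k=M+k^{-1}(1+\operatorname{tr}M)\,\mathrm{Id}$. Let $\psi_k$ be the map given by Theorem 2.1 for $M_k$, and set $\ell_k=\ell\circ\psi_k^{-1}$.

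The map $\ell_k$ satisfies (A1), with boundary map $w_k=w\circ\psi_k^{-1}$. To identify its trace, split $\ell$ into the harmonic extension of its trace, which is continuous on $\bar B$, and an element of $H^1_0$. Moreover,
$$
E(\ell_k)=\frac12\int_B\operatorname{tr}(MM_k^{-1})\sqrt{\det M_k}\le\int_B\sqrt{\det M_k}\longrightarrow A(\ell) \tag{2.2}
$$
by dominated convergence.

Since $\deg w_k=1$, the harmonic extension of $w_k$ has a zero in $B$. Compose $\ell_k$ with a conformal automorphism of $B$ that sends $0$ to this zero, and then with a rotation. This does not change $E(\ell_k)$, and it allows us to assume
$$
(\widehat{w_k})_0=0,\qquad (\widehat{w_k})_1\ge0 .
$$
Theorems 3.1 and 3.2 below now give
$$
E(\ell_k)\ge3\sqrt2\,\pi+\frac{\pi}{100}\Big(1-(\widehat{w_k})_1^2\Big)+R(\ell_k), \tag{2.3}
$$
where $R\ge0$ is defined in (3.2). Together with (2.2), this proves the inequality.

Suppose that $A(\ell)=3\sqrt2\,\pi$. Then (2.2) and (2.3) imply
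$$
E(\ell_k)\to E(\ell_0),\qquad R(\ell_k)\to0,\qquad w_k\to e^{i\theta}\ \text{in } L^2(\partial B).
$$
A subsequence of $\ell_k$ converges weakly in $H^1$ to a map $\ell_*$ with the same trace as $\ell_0$. By lower semicontinuity, every square in (3.2) vanishes for $\ell_*$. Solving these first-order equations gives $\ell_*=\ell_0$. Since the energies converge, the convergence is strong in $H^1$.

For bounded continuous $\chi$, the integral $\int_B\chi(\ell_k)|\partial_1\ell_k\wedge\partial_2\ell_k|$ equals the corresponding integral for $\ell$, by change of variables. It also converges to the corresponding integral for $\ell_0$. Hence the two push-forward measures coincide. The converse is immediate. $\square$

Let $\lambda_1,\lambda_2$ denote the singular values of $\nabla u$. The double covering conjecture is the case $\phi(t)=t^2-2$ of the next theorem.

**Theorem 2.4.** *Let $\phi:[2,\infty)\to\mathbb R$ be convex and strictly increasing. If $u$ satisfies (A2), then*
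$$
\int_B\phi(\lambda_1+\lambda_2)\ge\pi\,\phi\big(3/\sqrt2\big),
$$
*with equality if and only if $u=u_{\rm dc}$.*

**Proof.** The scaled graph $\ell=\sqrt2\,(z,u)$ satisfies (A1) with $w(z)=z$. Since $\lambda_1\lambda_2=1$, its area element is
$$
2\sqrt{(1+\lambda_1^2)(1+\lambda_2^2)}=2(\lambda_1+\lambda_2).
$$
By Theorem 2.3, the mean of $\lambda_1+\lambda_2$ over $B$ is at least $3/\sqrt2$. Jensen's inequality gives the bound.

For $u_{\rm dc}$ the singular values are $\sqrt2$ and $1/\sqrt2$, so equality holds. Conversely, equality forces $A(\ell)=3\sqrt2\,\pi$. The area element is positive, so Theorem 2.3 gives $\sqrt2\,(z,u(z))\in C_{1,2}$ for a.e. $z$. This means that $u=u_{\rm dc}$. $\square$

**Theorem 2.5.** *Assume (A3) and let $\delta>0$. Then $I$ has exactly one minimizer in $\mathcal U_\delta$, and this minimizer is radial.*

**Proof.** Let $u\in\mathcal U_\delta$ have finite energy. By (2.1), the means of $Ju$ and $u_z$ over $B$ are $\delta$ and $0$. With $v$ defined by (4.1) and $\Phi$ by (5.1), identity (1.1) gives
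$$
I(u)=\pi\delta+\pi v(\delta)+\Phi(B).
$$
By Theorem 5.1, $\Phi(B)\ge0$. By Theorem 4.1, exactly one radial map has $\Phi(B)=0$. By Theorem 5.2, every map in $\mathcal U_\delta$ with $\Phi(B)=0$ is radial. $\square$

## 3 Energy estimates for Lagrangian discs

This section proves the two estimates used in (2.3). Throughout,
$$
\sigma_j=\sqrt{j(j+1)},\qquad j\in\mathbb Z .
$$
These numbers are real, because the product of two consecutive integers is nonnegative.

### 3.1 Estimate in the interior

For $\ell=(f,g)$ and $s\le0$, put $F_j(s)=\hat f_j(e^s)$ and $G_j(s)=\hat g_j(e^s)$. We add to the energy the integral of $Jf-Jg$ against the weight $-\log|z|$, in the integrated form (1.2).

**Theorem 3.1.** *If $\ell=(f,g)\in H^1(B;\mathbb C^2)$ is Lagrangian, then*
$$
E(\ell)=\pi\sum_j\Big(\sigma_j|F_j(0)|^2+\sigma_{j-1}|G_j(0)|^2\Big)+R(\ell), \tag{3.1}
$$
*where*
$$
R(\ell)=\pi\sum_j\int_{-\infty}^0\Big(|F_j'-\sigma_jF_j|^2+|G_j'-\sigma_{j-1}G_j|^2\Big)ds . \tag{3.2}
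$$

**Proof.** By Parseval's identity,
$$
E(\ell)=\pi\sum_j\int_{-\infty}^0\Big(|F_j'|^2+j^2|F_j|^2+|G_j'|^2+j^2|G_j|^2\Big)ds .
$$
The Lagrangian condition and (2.1) give $\sum_j j(|F_j(s)|^2-|G_j(s)|^2)=0$ for every $s$. We integrate this identity in $s$, multiply by $\pi$, and add it to the energy. All sums and integrals converge absolutely, since $|j|\le j^2$. The result is
$$
E(\ell)=\pi\sum_j\int_{-\infty}^0\Big(|F_j'|^2+\sigma_j^2|F_j|^2+|G_j'|^2+\sigma_{j-1}^2|G_j|^2\Big)ds .
$$
It remains to apply to each term the identity
$$
\int_{-\infty}^0\big(|F'|^2+\sigma^2|F|^2\big)ds=\sigma|F(0)|^2+\int_{-\infty}^0|F'-\sigma F|^2ds .
$$
This is trivial if $\sigma=0$. If $\sigma>0$, the function concerned lies in $H^1(-\infty,0)$, so it vanishes at $-\infty$, and the identity follows by expanding the square. $\square$

### 3.2 Estimate on the boundary

Under (A1), the sum in (3.1) depends on the unknown boundary map $w$. The next theorem shows that it is smallest for rotations, once the mean of $w$ is zero.

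**Theorem 3.2.** *Let $w:\partial B\to\partial B$ be a continuous map of degree one in $H^{1/2}$. Let $\alpha_j$ and $\beta_j$ be the Fourier coefficients of $w$ and $w^2$. If $\alpha_0=0$, then*
$$
2\sum_j\sigma_j|\alpha_j|^2+\sum_j\sigma_{j-1}|\beta_j|^2\ \ge\ 3\sqrt2+\frac{1-|\alpha_1|^2}{100}. \tag{3.3}
$$

**Proof.** Put $d_j=\sigma_j-j+1-\sqrt2$. Then $d_0=1-\sqrt2$ and $d_1=0$. The difference $\sigma_j-j=(1+\sqrt{1+1/j})^{-1}$ increases for $j\ge1$, and $\sigma_j-j\ge1$ for $j\le-1$. Hence
$$
d_j\ge\sqrt6-\sqrt2-1>0.035\quad(j\ge2),\qquad d_j\ge2-\sqrt2>0.585\quad(j\le-1).
$$
By Parseval's identity and Theorem 2.2,
$$
\sum_j|\alpha_j|^2=\sum_j|\beta_j|^2=1,\qquad \sum_jj|\alpha_j|^2=1,\qquad \sum_jj|\beta_j|^2=2 .
$$
So the left side of (3.3) equals $3\sqrt2+\Delta$, where
$$
\Delta=2\sum_jd_j|\alpha_j|^2+\sum_jd_{j-1}|\beta_j|^2 .
$$
Since $\alpha_0=0$, the only term that can be negative is $d_0|\beta_1|^2$. Let
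$$
X=\sum_{j\ge2}|\alpha_j|^2,\qquad Y=\sum_{j\le-1}|\alpha_j|^2,\qquad\text{so that}\quad X+Y=1-|\alpha_1|^2\le1 .
$$
Using $\alpha_0=0$ again,
$$
\beta_1=\sum_j\alpha_j\alpha_{1-j}=2\sum_{j\ge2}\alpha_j\alpha_{1-j},\qquad\text{and so}\quad|\beta_1|^2\le4XY .
$$
Since $4(\sqrt2-1)<1.66$, we obtain $\Delta\ge0.07X+1.17Y-1.66XY$. Finally,
$$
0.06X+1.16Y\ge(0.06X+1.16Y)(X+Y)\ge\big(\sqrt{0.06}+\sqrt{1.16}\big)^2XY\ge1.74\,XY .
$$
Therefore $\Delta\ge0.01(X+Y)$, which is (3.3). $\square$

## 4 A radial problem and its multipliers

From here on we assume (A3). Define
$$
v(\delta)=\inf\Big\{\frac1\pi\int_B\big(2|u_{\bar z}|^2+H(Ju)\big):\ u\in\mathcal U_\delta\ \text{radial}\Big\}. \tag{4.1}
$$
Let $u=\rho(r)e^{2i\theta}\in\mathcal U_\delta$. By (2.1), the mean of $Ju$ over $B_r$ is $m=2\rho^2/r^2>0$. Direct computation gives
$$
Ju=\frac{2\rho\rho'}{r},\qquad 2|u_{\bar z}|^2=\frac12\Big(\rho'-\frac{2\rho}r\Big)^2=\frac{(Ju-2m)^2}{4m}. \tag{4.2}
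$$

**Theorem 4.1.** *The infimum in (4.1) is attained by exactly one map. The function $v$ is convex on $(0,\infty)$, and*
$$
H(\delta)<v(\delta)\le H(\delta)+\delta/4 . \tag{4.3}
$$
*For each $\delta>0$ there are a subgradient $b$ of $v$ at $\delta$ and a number $\tau\in(0,\frac12]$ such that*
$$
H(J)\ge v(\delta)+b(J-\delta)+\tau(J-2\delta)+\tau^2\delta\qquad\text{for all }J>0 . \tag{4.4}
$$

**Proof.** Jensen's inequality gives $v(\delta)\ge H(\delta)$. The choice $\rho=\sqrt{\delta/2}\,r$ gives the upper bound in (4.3).

A minimizing sequence is bounded in $H^1(B)$, by (1.1) and Jensen's inequality. Along a subsequence, the profiles $\rho$ converge locally uniformly on $(0,1]$, and the Jacobians converge weakly in $L^2_{\rm loc}(0,1]$. After subtracting from $H$ a supporting affine function, whose integral is fixed by the boundary data, we have a nonnegative convex integrand. Lower semicontinuity shows that the limit is a minimizer. Its Jacobian is positive a.e., because $H(t)\to\infty$ as $t\to0$.

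Both $m$ and $Ju$ are linear in $\rho^2$, and the last expression in (4.2) is convex in $(m,Ju)$. Taking convex combinations of $\rho^2$ shows that $v$ is convex. The convexity inequality for that expression is strict unless the ratios $Ju/m=r\rho'/\rho$ of the two maps agree. Two minimizers therefore have the same $\rho'/\rho$ and the same boundary value, so they coincide.

If $v(\delta)=H(\delta)$, then the minimizer has $u_{\bar z}=0$, so $Ju=2\delta r^2$. Equality in Jensen's inequality then makes $H$ affine on $(0,2\delta)$, contrary to (A3). This proves (4.3).

Next fix $J>0$, and for small $t>0$ let $\delta_t=(\delta-tJ)/(1-t)$. On the annulus $1-t<r^2<1$, take the radial map with $2\rho^2=\delta-J(1-r^2)$, whose Jacobian is $J$. On the inner disc, take the rescaled minimizer for $\delta_t$. The two maps agree on the common circle, and (4.2) gives
$$
v(\delta)\le(1-t)v(\delta_t)+t\Big(\frac{(J-2\delta)^2}{4\delta}+H(J)\Big)+O(t^2).
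$$
If $v$ is differentiable at $\delta$, letting $t\to0$ yields, with $b=v'(\delta)$,
$$
H(J)\ge c(J):=v(\delta)+b(J-\delta)-\frac{(J-2\delta)^2}{4\delta}\qquad\text{for all }J>0 .
$$
For any other $\delta$ we approach from the right through points of differentiability. The same inequality follows, with $b$ the right derivative of $v$.

The nonnegative function $H-c$ tends to infinity at both ends of $(0,\infty)$, so it has a minimum point $J_*$. Then $c'(J_*)$ is a subgradient of $H$ at $J_*$, and $H$ lies above the tangent to $c$ at $J_*$. This is (4.4) with $\tau=(2\delta-J_*)/(2\delta)$. Setting $J=\delta$ in (4.4) gives $\tau(1-\tau)\delta\ge v(\delta)-H(\delta)>0$, so $\tau>0$.

If $\tau>\frac12$, we claim that (4.4) also holds with $\frac12$ in place of $\tau$. For $J\ge\delta$, the right side of (4.4) is nondecreasing in $\tau\ge\frac12$, so this is clear. For $J\le\delta$, (4.3) and the convexity of $v$ give
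$$
H(J)\ge v(J)-\frac J4\ge v(\delta)+b(J-\delta)-\frac J4\ge v(\delta)+b(J-\delta)+\frac{J-2\delta}2+\frac\delta4 .
$$
This proves the claim. $\square$

## 5 Sliding discs

Let $u\in H^1(B;\mathbb C)$ satisfy $Ju>0$ a.e. and $H(Ju)\in L^1(B)$. No boundary condition is imposed yet. For a disc $D\subset B$, let $\delta_D$ and $a_D$ be the means over $D$ of $Ju$ and $u_z$, and define
$$
\Phi(D)=\int_D\big(2|u_{\bar z}|^2+H(Ju)\big)+|D|\big(|a_D|^2-v(\delta_D)\big). \tag{5.1}
$$
By (2.1), the term $|a_D|^2$ penalizes the mode $j=1$ on $\partial D$.

We start with a pointwise inequality. Given $\delta>0$ and $a\in\mathbb C$, take $b$ and $\tau$ from Theorem 4.1, and put
$$
\Psi=2|u_{\bar z}|^2+H(Ju)-v(\delta)-b(Ju-\delta)+2\operatorname{Re}(\bar a u_z)-|a|^2 .
$$
On a circle with outward normal $n=e^{i\theta}$, let
$$
T=nu_z-\bar nu_{\bar z},\qquad S=\bar nu_{\bar z}.
$$
Then $iT$ is the tangential derivative of $u$, and $T+2S$ is its normal derivative. Also $nu_z=T+S$ and $Ju=|T|^2+2\operatorname{Re}(T\bar S)$. Inserting (4.4) and completing the square in $S$, we get
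$$
\Psi\ge2\Big|S+\frac{\tau T+an}2\Big|^2+\frac{\tau(2-\tau)}2\big(|T|^2-2\delta\big)+(2-\tau)\operatorname{Re}(\overline{an}\,T)-\frac32|a|^2 . \tag{5.2}
$$
Dropping the first term and completing the square in $T$ gives
$$
\Psi\ge\frac{\tau(2-\tau)}2\Big(\Big|T+\frac{an}\tau\Big|^2-2\delta-\frac{2(1+\tau)}{\tau^2(2-\tau)}|a|^2\Big). \tag{5.3}
$$

**Theorem 5.1.** *For every disc $D\subset B$ we have $\Phi(D)\ge0$.*

**Proof.** Suppose not. Then $\Phi(D)+\epsilon|D|$ takes a negative value for some $\epsilon>0$. By Jensen's inequality and (4.3),
$$
\Phi(D)\ge|D|\big(|a_D|^2-\delta_D/4\big)\ge-\frac14\int_DJu . \tag{5.4}
$$
The right side tends to zero uniformly with the radius, and $\Phi$ is continuous in the centre and the radius. So $\Phi(D)+\epsilon|D|$ attains a negative minimum. By translating and rescaling both $z$ and $u$, we may assume that the minimizing disc is $B$.

Put $\delta=\delta_B$ and $a=a_B$, and define $\Psi$ with these values. Since $\Phi(B)<0$, (5.4) gives
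$$
4|a|^2<\delta . \tag{5.5}
$$

*Step 1: shrinking the disc.* Fix $\zeta\in\mathbb C$ with $|\zeta|\le\frac13$. Let $D_t$ be the disc with centre $-t\zeta$ and radius $1-t$. The circles $\partial D_t$ are nested. In the coordinates $z=-t\zeta+(1-t)e^{i\theta}$, the area element is $(1-t)V\,dt\,d\theta$, where
$$
V=1+\operatorname{Re}(\bar\zeta e^{i\theta})\ge\tfrac23,\qquad\langle V\rangle=1 .
$$
By the Cauchy–Schwarz inequality,
$$
|a_{D_t}-a|\le C\sqrt t\,\|u_z\|_{L^2(B\setminus D_t)}+Ct=o(\sqrt t).
$$
Hence $|a_{D_t}|^2=2\operatorname{Re}(\bar a\,a_{D_t})-|a|^2+o(t)$. Also $v(\delta_{D_t})\ge v(\delta)+b(\delta_{D_t}-\delta)$. Therefore
$$
\Phi(B)=\int_B\Psi,\qquad \Phi(D_t)\le\int_{D_t}\Psi+o(t).
$$
The minimality of $B$ now implies $\int_{B\setminus D_t}(\Psi+\epsilon)\le o(t)$. So there is a sequence $t_k\to0$, avoiding any given null set, such that $\langle V\Psi\rangle\le-\epsilon/2$ on $\partial D_{t_k}$.

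By (5.3), the functions $T$ on these circles are bounded in $L^2(0,2\pi)$. The traces of $u$ on these circles converge in $L^2(0,2\pi)$ to its trace on $\partial B$. It follows that $u|_{\partial B}\in H^1$, and that the functions $T$ converge weakly to $-i\partial_\theta u|_{\partial B}$. Let
$$
h=-i\partial_\theta u|_{\partial B}+ae^{i\theta}/\tau ,
$$
which does not depend on $\zeta$. Weak lower semicontinuity in (5.3) gives
$$
\langle V|h|^2\rangle<2\delta+\frac{2(1+\tau)}{\tau^2(2-\tau)}|a|^2\qquad\text{whenever }|\zeta|\le\tfrac13 . \tag{5.6}
$$

*Step 2: Fourier form.* By (2.1), $a=\hat u_1(1)$. Thus $\hat h_0=0$, $\hat h_1=(1+1/\tau)a$, and $\hat h_j=j\hat u_j(1)$ for all other $j$. Again by (2.1),
$$
\delta=|a|^2+\sum_{j\ne0,1}\frac{|\hat h_j|^2}{j}. \tag{5.7}
$$
Since $\tau\le\frac12$, we have $2(1+\tau)\le(1+2\tau)(2-\tau)$. This is equivalent to
$$
2+\frac{2(1+\tau)}{\tau^2(2-\tau)}\le1+\Big(1+\frac1\tau\Big)^2 .
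$$
Substituting (5.7) into (5.6) and using this inequality, we find
$$
\sum_{j\ne0,1}\Big(1-\frac2j\Big)|\hat h_j|^2+\operatorname{Re}\Big(\bar\zeta\sum_j\hat h_j\overline{\hat h_{j+1}}\Big)<|a|^2 . \tag{5.8}
$$
The negative indices decouple, because $\hat h_0=0$. Their total contribution to the left side is nonnegative, because $|\zeta|\le1$. We discard them, and write
$$
X_j=|\hat h_j|\quad(j=1,2,3),\qquad Y^2=\sum_{j\ge4}|\hat h_j|^2,\quad Y\ge0 .
$$

*Step 3: two choices of $\zeta$.* Taking $\zeta=0$ in (5.8) gives
$$
\tfrac13X_3^2+\tfrac12Y^2<|a|^2 .
$$
In particular, $X_3\le3|a|\le X_1$. By (5.5) and (5.7),
$$
3|a|^2<\tfrac12X_2^2+\tfrac13X_3^2+\tfrac14Y^2<\tfrac12X_2^2+|a|^2,
$$
so $X_2>2|a|$.

Now take $|\zeta|=\frac13$ with $\bar\zeta\,\hat h_1\overline{\hat h_2}=\frac13X_1X_2$. Since $\sum_{j\ge3}|\hat h_j||\hat h_{j+1}|\le X_3Y+Y^2$, inequality (5.8) yields
$$
\begin{aligned}
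|a|^2&>\tfrac13X_3^2+\tfrac12Y^2+\tfrac13\big(X_2(X_1-X_3)-X_3Y-Y^2\big)\\
&=\tfrac16X_3^2+\tfrac16(X_3-Y)^2+\tfrac13X_2(X_1-X_3)\\
&\ge\tfrac16X_3^2+\tfrac23|a|\big(3|a|-X_3\big)\\
&=\tfrac16\big(X_3-2|a|\big)^2+\tfrac43|a|^2 .
\end{aligned}
$$
This contradiction completes the proof. $\square$

### 5.1 Uniqueness analysis

Once Theorem 5.1 is known, concentric discs suffice for the case of equality.

**Theorem 5.2.** *If $u\in\mathcal U_{\delta_0}$ for some $\delta_0>0$, $I(u)<\infty$ and $\Phi(B)=0$, then $u$ is radial.*

**Proof.** Put $a(r)=a_{B_r}=\hat u_1(r)/r$ and $\delta(r)=\delta_{B_r}$. These functions are locally absolutely continuous on $(0,1]$. Moreover, $a'\in L^2_{\rm loc}(0,1]$ and $a(1)=0$. On each circle $\partial B_r$, define $\Psi$, $b$ and $\tau$ using $a(r)$ and $\delta(r)$.

The function $v(\delta(\cdot))-b\,\delta(\cdot)$, with $b$ frozen, has a minimum at the radius $r$. Hence $(v\circ\delta)'=b\,\delta'$ a.e. Differentiating (5.1), we get
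$$
\frac{d}{dr}\Phi(B_r)=2\pi r\langle\Psi\rangle\qquad\text{for a.e. }r .
$$
By (2.1),
$$
\hat T_0=0,\qquad\hat T_1=a,\qquad\delta=\sum_{j\ne0}|\hat T_j|^2/j .
$$
Differentiating $\pi r^2a=\int_{B_r}u_z$ gives $ra'=2\hat S_1$. Averaging (5.2) and using $\tau\le\frac12$, we obtain
$$
\langle\Psi\rangle\ge2\Big\langle\Big|S+\frac{\tau T+an}2\Big|^2\Big\rangle+\frac{\tau(2-\tau)}2\sum_{j\ne0,1}\Big(1-\frac2j\Big)|\hat T_j|^2-\frac38|a|^2 . \tag{5.9}
$$
Keeping only the mode $j=1$ in the first term gives
$$
\langle\Psi\rangle\ge\tfrac12|ra'+(1+\tau)a|^2-\tfrac38|a|^2\ge\tfrac14|ra'|^2-\tfrac32|a|^2 .
$$
On the other hand, Theorem 5.1 gives
$$
2\pi\int_r^1\langle\Psi\rangle\,t\,dt=\Phi(B)-\Phi(B_r)\le0 . \tag{5.10}
$$

Fix $r_0>0$ and let $y(r)=\int_r^1|a'|^2$. Since $a(1)=0$, we have $|a|^2\le y$. The last two displays then imply
$$
y(r)\le C(r_0)\int_r^1y(t)\,dt\qquad\text{for } r_0\le r\le1 .
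$$
By Gronwall's lemma $y=0$, and hence $a\equiv0$.

The right side of (5.9) is now nonnegative, so by (5.10) it vanishes for a.e. $r$. Since $\tau>0$, this gives $\hat T_j=0$ for $j\ne2$, and $S=-\tau T/2$. Thus $u=\hat u_0(r)+\hat u_2(r)e^{2i\theta}$ and $\partial_ru=(1-\tau)T$. In other words,
$$
\hat u_0'=0,\qquad r\hat u_2'=2(1-\tau)\hat u_2 .
$$
Here $\hat u_2\ne0$, because $2|\hat u_2|^2=r^2\delta>0$. As $\tau$ is real, the argument of $\hat u_2$ is constant. The boundary condition now gives $\hat u_0=0$ and $\hat u_2>0$. $\square$

## 6 Examples

We close with three examples that indicate the range of the results.

**Example 1.** Consider the incompressible energy $\lambda_1^\kappa+\lambda_2^\kappa$ with $\kappa\ge1$, and write $\lambda_{1,2}=e^{\pm t}$. The derivative of $2\cosh\kappa t$ with respect to $2\cosh t$ is $\kappa\sinh\kappa t/\sinh t$, which is positive and nondecreasing for $t>0$. So Theorem 2.4 applies to this energy, and to every Ogden energy that is a positive combination of such terms. In particular,
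$$
\int_B|\nabla u|^2\ge\frac{5\pi}2\qquad\text{under (A2)}.
$$
In each case the unique minimizer is $u_{\rm dc}$, which is Lipschitz but not $C^1$.

**Example 2.** To model a nearly incompressible material, take $\delta=1$ and $H=\Lambda H_0$. Here $H_0$ satisfies (A3), and $H_0(1)=0<H_0(t)$ for $t\ne1$. By Theorem 2.5, the global minimizer $u_\Lambda=\rho_\Lambda(r)e^{2i\theta}$ is unique and radial for every $\Lambda>0$. Thus symmetry does not break at any value of $\Lambda$.

Comparison with $u_{\rm dc}$ and Jensen's inequality give
$$
\Lambda r^2H_0\big(2\rho_\Lambda^2/r^2\big)\le\tfrac14 .
$$
Each $\rho_\Lambda$ is increasing, so $u_\Lambda\to u_{\rm dc}$ uniformly as $\Lambda\to\infty$. For the functions $H$ considered in [3], Theorem 2.5 shows that the singular radial solution found there is the unique global minimizer. Hence a smooth, strictly polyconvex energy can have a unique minimizer, among all orientation-preserving maps with given smooth boundary values, whose Jacobian vanishes at a point.

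**Example 3.** Let $q=p+1$ with $p\ge1$. The cone $C_{p,q}$ is parametrized by
$$
r^{\sigma_p}\big(\sqrt q\,e^{ip\theta},\sqrt p\,e^{iq\theta}\big),
$$
and the remainder (3.2) vanishes for this map. By Theorem 3.1, it is the unique minimizer of the Dirichlet energy among Lagrangian maps with the same trace.

For $p\ge2$, however, the analogue of Theorem 3.2 is false. The map $w=e^{i(\theta+\epsilon\sin2\theta)}$ has mean zero. For the trace $(\sqrt q\,w^p,\sqrt p\,w^q)$, the sum in (3.1) differs from its value at $\epsilon=0$ by
$$
\tfrac14\,pq(p+q)\big(\sigma_{p+2}+\sigma_{p-2}-2\sigma_p\big)\epsilon^2+o(\epsilon^2).
$$
This is negative for small $\epsilon\ne0$, since $\sqrt{t(t+1)}$ is strictly concave for $t\ge0$. So the argument of Section 3 does not decide whether these cones minimize area.
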